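# The threshold for subquadratic estimation of metric Steiner tree cost is 5/3

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $(V,w)$ be an $n$-point metric with terminals $T\subseteq V$, and let $\mathrm{OPT}$ be the least weight of a tree containing $T$. An algorithm knows $V$ and $T$ and queries distances. It *estimates within factor* $\alpha$ if its output lies in $[\mathrm{OPT},\alpha\,\mathrm{OPT}]$ with probability at least $2/3$.

**Previous results.**

- Factor $2+\varepsilon$ takes $\tilde O(n)$ queries (Czumaj and Sohler [CS]).
- Every fixed factor below $5/3$ needs $\Omega(n^2)$ queries (Chen, Khanna and Tan [CKT]).
- Factor $5/3$ takes $O(n|T|)$ queries [CKT, Z, D], which is quadratic in general.
- Some factor below 2 takes $\tilde O(n^{13/7})$ queries [CKT], improved to $\tilde O(n^{5/3})$ in [MRTV25]. Lower bounds of $\tilde\Omega(n^{6/5})$ and $\tilde\Omega(n^{7/5})$ appear in [CKT] and [MTV].

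The best previous bounds are due to Mahabadi, Roghani, Tarnawski and Vakilian [MRTV26]. They obtain factor $2-\eta_0$ with $\tilde O(n^{3/2})$ queries, for a constant $\eta_0<10^{-9}$. They also show that every fixed factor below 2 needs $\Omega(n^{3/2-\varepsilon})$ queries for each $\varepsilon>0$. They ask whether a substantially better factor, such as $1.9$, is possible with $o(n^2)$ queries.

**New results.** We answer this question with the best possible factor, and we strengthen their lower bound.

**Theorem 1.** There is an absolute constant $\delta>0$ such that $\mathrm{OPT}$ can be estimated within factor $5/3$ using $O(n^{2-\delta})$ queries.

**Theorem 2.** For every fixed $\eta\in(0,1)$, estimation within factor $2-\eta$ requires $n^{3/2}/(\log n)^{O_\eta(1)}$ expected queries on some instance.

By Theorem 1 and [CKT], a fixed factor $\alpha$ is achievable with $o(n^2)$ queries if and only if $\alpha\ge5/3$. By Theorem 2 and [MRTV26], the query complexity for fixed $\alpha\in[2-\eta_0,2)$ is $\tilde\Theta(n^{3/2})$.

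Theorem 1 bounds queries, not running time, and our $\delta$ is very small. Whether factor $5/3$ is possible with $\tilde O(n^{3/2})$ queries remains open.

**Approach.** We split the problem at a distance scale. At small scales we can afford to connect a random sample of points to a root. This leaves a graph of small degree, on which a local algorithm achieves factor $1.65$ (Section 2). At large scales a small net represents the terminals, and we get a factor slightly below $5/3$ (Section 3). The slack in these two factors pays for the split (Section 4). Section 5 proves Theorem 2 and is independent of the rest.

**Tools.** *Reading the row* of a point means querying all its distances. A family of trees is *connecting* if their terminal sets form a connected hypergraph on all the terminals. We use the standard fact that the terminal minimum spanning tree weighs between $\mathrm{OPT}$ and $2\,\mathrm{OPT}$, and three published results.

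1. **[CS]** With $\tilde O(n)$ queries one can compute a number $\Lambda$ that lies in $[\mathrm{OPT},3\,\mathrm{OPT}]$ with probability at least $0.99$.
2. **Borchers and Du [BD].** For every $\varepsilon>0$ there is $q$ such that every instance, with zero distances allowed, has a connecting family of trees with at most $q$ vertices each and total weight at most $(1+\varepsilon)\mathrm{OPT}$. (They bound the number of terminals per tree. Shortcutting then bounds the number of vertices.)
3. **Ghaffari [G].** Given adjacency-list access to a graph with $n^{O(1)}$ vertices and maximum degree $\Delta$, a randomized algorithm answers membership questions about one maximal independent set, determined by its random string. With probability at least $1-n^{-2}$, every answer takes $(\Delta\log n)^{O(1)}$ accesses.

## 2. Small scales

For $\tau>0$, define
$$F_\tau=\min_E\bigl(w(E)+\tau\cdot\#\{\text{components of }(V,E)\text{ containing a terminal}\}\bigr).$$

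**Proposition 3.** There is an absolute constant $C\ge1$ with the following property. Given $\tau>0$ and $\xi\in[1/n,1/2]$, an algorithm, with probability $1-O(1/n)$, reads $O(\xi n+(\xi^{-1}\log n)^C)$ rows and returns $\widehat F$ with
$$F_\tau\le\widehat F\le1.65F_\tau+8\xi n\tau .$$

The proof combines landmark sampling as in Thorup and Zwick [TZ], loss contraction [KZ, RZ], counting of small components [CRT], and layered local simulation [NO].

Scale so that $\tau=1$. Put $\Gamma=\xi^{-1}\log n$ and $\varepsilon=10^{-3}$, and take $q$ from [BD].

### 2.1 Reduction to small degree

Sample a set $R_0$ of $\lceil\xi n\rceil$ independent uniform points and read their rows. This gives $r_0(x)=\min\{1,w(x,R_0)\}$ for every $x$. Let $G_0$ be the graph of pairs $xy$ with $w(x,y)<\max\{r_0(x),r_0(y)\}$.

Put $b=\lceil2\xi^{-1}\ln n\rceil$. The sample misses any fixed set of $b$ points with probability at most $n^{-2}$. So, with probability at least $1-1/n$, each $x$ has fewer than $b$ points at distance less than $r_0(x)$. Assume this holds. Then $G_0$ has at most $nb$ edges.

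Call a point *heavy* if its degree in $G_0$ exceeds $D=2b/\xi$. Let $R$ consist of $R_0$ and the heavy points, so $|R|\le3\xi n$. Define
$$r(x)=\min\{1,w(x,R)\},\qquad G=\{xy:\ w(x,y)<\max\{r(x),r(y)\}\}.$$
We have $G\subseteq G_0$, and the points of $R$ are isolated in $G$. Hence $G$ has maximum degree at most $D$.

One row decides whether a point is heavy. If $x$ is not heavy, every heavy point closer to it than $r_0(x)$ is among its at most $D$ neighbors in $G_0$. Thus $r(x)$ and the $G$-neighbors of $x$ can be found by reading $O(D^2)$ rows.

Add a new terminal $\rho$. For the rest of this section the terminals are $T^+=T\cup\{\rho\}$. Since $r$ is 1-Lipschitz,
$$d(x,\rho)=r(x),\qquad d(x,y)=\min\{w(x,y),\,r(x)+r(y)\}$$
defines a pseudometric. On edges of $G$ we have $d=w<1$. For distinct $x,y\in V$,
$$xy\notin G\quad\Longrightarrow\quad d(x,y)\ge\max\{r(x),r(y)\}.\tag{1}$$

Let $\mathrm{OPT}'$ be the Steiner tree cost of $T^+$ under $d$. Then
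$$\mathrm{OPT}'\le F_1\le\mathrm{OPT}'+3\xi n.\tag{2}$$
The first inequality holds because $d\le w$ and $r\le1$. For the second, expand an optimal tree into $w$-edges and edges to $\rho$. Replace each edge $x\rho$ with $r(x)<1$ by an edge from $x$ to its nearest point in $R$, and delete the other edges at $\rho$. Every component with a terminal now contains a point of $R$ or an endpoint of a deleted edge of weight 1.

### 2.2 Gadgets

A *gadget* is a tree $K$ with between 2 and $q$ vertices such that $K-\rho$ is a connected subgraph of $G$ and every nonterminal has degree at least 3.

**Lemma 4.** There is a connecting family $Z^*$ of gadgets with total $d$-weight at most $(1+\varepsilon)\mathrm{OPT}'$.

*Proof.* By [BD], some connecting family of trees with at most $q$ vertices each satisfies this weight bound. Choose one with the fewest edges, counting edges not incident to $\rho$ twice. Split its trees at $\rho$ and discard trees without edges. By minimality no nonterminal has degree 1 or 2, since it could be deleted or shortcut.

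Suppose a tree has an edge $xy\notin G$ with $x,y\in V$. Delete it, leaving two trees. By minimality the hypergraph now has two components. Say the tree containing $x$ belongs to the component without $\rho$, and add $x\rho$ to that tree. The family is connecting again, its weight has not increased by (1), and its edge count is smaller. This is a contradiction. ∎

Root each gadget $K$ at a terminal, and let each nonterminal select its cheapest edge to a child. Make these choices by a fixed rule. The *loss* $\ell(K)$ is the total weight of the selected edges. Every nonterminal has at least two children, so
$$\ell(K)\le d(K)/2 .$$

The selected edges form disjoint paths, each containing exactly one terminal. Contracting them leaves a tree on the terminals of $K$. We call its edges the *links* of $K$. A link $e$ keeps the weight $|e|$ of the edge it came from, so the links weigh $d(K)-\ell(K)$ in total.

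For a set $Z$ of gadgets, put $\ell(Z)=\sum_{K\in Z}\ell(K)$. Let $H_Z$ be the weighted multigraph on $T^+$ consisting of the edges of $G$ between terminals, all edges $x\rho$ with $x\in T$, and the links of the gadgets in $Z$. Undoing the contractions gives
$$\mathrm{OPT}'\le\operatorname{mst}(H_Z)+\ell(Z).\tag{3}$$
By (1), we also have:

**(P)** Any two terminals $x,y$ are joined in $H_Z$ by a path whose edges each weigh at most $d(x,y)$.

In particular, $\operatorname{mst}(H_\varnothing)$ is at most the weight of a minimum spanning tree of $(T^+,d)$, and hence at most $2\,\mathrm{OPT}'$.

### 2.3 A greedy algorithm with a constant number of rounds

The *levels* are the numbers $\theta=\xi(1+\varepsilon)^j<1$, for integers $j\ge0$. By telescoping,
$$\sum_{\text{levels }\theta<x}\varepsilon\theta\le(1+\varepsilon)x.\tag{4}$$

A *cell* at level $\theta$ is a component of the subgraph of $H_Z$ formed by the edges of weight at most $\theta$. Cells at different levels are regarded as distinct. A cell is *small* if it avoids $\rho$ and has at most $1/\xi$ terminals. A small cell at level $\theta$ has *value* $\varepsilon\theta$. Let $\Phi(Z)$ be the total value of all small cells.

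We have $\operatorname{mst}(H_Z)=\int_0^1\kappa(\theta)\,d\theta$, where $\kappa(\theta)$ counts the components at threshold $\theta$ that avoid $\rho$. At each level at most $\xi n$ of these are not small, and the interval $[0,\xi]$ contributes at most $\xi n$. With (4) this gives
$$\operatorname{mst}(H_Z)-3\xi n\le\Phi(Z)\le(1+\varepsilon)\operatorname{mst}(H_Z).\tag{5}$$
For the right inequality, apply (4) to the weight of each edge of a minimum spanning tree.

**A round with price $\lambda\in(0,1]$** changes $Z$ to $Z'$ as follows.

1. Color each small cell red or blue, uniformly and independently. All other cells are blue.
2. A red cell at level $\theta$ is *available* to a gadget $K$ if $\varepsilon d(K)/q\le\theta<d(K)$ and adding the links of $K$ of weight at most $\theta$ connects it to a blue cell of that level.
3. A *bid* is a pair $(K,X)$, where $X$ is a nonempty set of cells available to $K$ whose total value satisfies $\ell(K)\le\lambda\operatorname{val}(X)$.
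4. Choose any maximal family of bids with pairwise disjoint cell sets, and add their gadgets to $Z$.

The range in step 2 contains at most $q'=\lceil1+\log_{1+\varepsilon}(q/\varepsilon)\rceil$ levels. Put
$$A_\lambda=(1+\varepsilon)^2\Bigl(\frac12+\frac1{2\lambda}+\varepsilon\Bigr)\mathrm{OPT}'.$$

**Lemma 5.** There is an absolute constant $c>0$ such that, for every $Z$:

(a) $0\le\ell(Z')-\ell(Z)\le\lambda\,(\Phi(Z)-\Phi(Z'))$;

(b) $\mathbb E\,(\Phi(Z')-A_\lambda)_+\le(1-c)\,(\Phi(Z)-A_\lambda)_+$.

*Proof.* Call the cells of the chosen bids *claimed*, and let $U$ be their total value. The loss increases by at most $\lambda U$. Every new small cell is a union of old small cells. At least one of these is unclaimed, because each claimed cell becomes connected to a blue cell. Hence $\Phi(Z)-\Phi(Z')\ge U$, which proves (a).

For (b), fix a level $\theta$. The links of $Z^*$ connect all its cells. Before the coloring, choose a spanning tree of such links and root it at the cell of $\rho$. Each small cell has a parent cell and a parent link $e$, which belongs to some $K\in Z^*$. The ends of $e$ lie in different cells and are at $d$-distance at most $d(K)$. So (P) gives $\theta<d(K)$. *Assign* the cell to $K$ if
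$$\theta\ge\max\{|e|,\ \varepsilon d(K)/q\}.$$
Let $X_K$ be the set of cells assigned to $K$ over all levels. These sets are disjoint.

A link is the parent link of at most one cell per level. By (4), the unassigned small cells therefore have total value at most
$$(1+\varepsilon)\sum_{K\in Z^*}\bigl(d(K)-\ell(K)+\varepsilon d(K)\bigr).$$
Call $K\in Z^*$ *good* if $\lambda\operatorname{val}(X_K)>\ell(K)$, and let $Y$ be the sum of $\operatorname{val}(X_K)$ over good $K$. Using $\ell(K)\le d(K)/2$ and Lemma 4,
$$Y\ge\Phi(Z)-(1+\varepsilon)\sum_{K\in Z^*}\Bigl((1+\varepsilon)d(K)+\bigl(\tfrac1\lambda-1\bigr)\ell(K)\Bigr)\ge\Phi(Z)-A_\lambda .$$

Call a good $K$ *lucky* if all cells of $X_K$ are red and all their parents outside $X_K$ are blue. Since $|X_K|\le qq'$, this has probability at least $4^{-qq'}$. If $K$ is lucky, following parent links shows that every cell of $X_K$ is available to $K$. Then $(K,X_K)$ is a bid, so by maximality $X_K$ contains a claimed cell.

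That cell has value at least $\varepsilon^2d(K)/q$, while $\operatorname{val}(X_K)\le2q\,d(K)$ by (4). Hence $U\ge c_1Y'$, where $c_1=\varepsilon^2/(2q^2)$ and $Y'$ is the sum of $\operatorname{val}(X_K)$ over lucky $K$.

Let $x=(\Phi(Z)-A_\lambda)_+$. If $x=0$, then (b) follows from (a). Otherwise $0<x\le Y$, and
$$(\Phi(Z')-A_\lambda)_+\le(x-c_1Y')_+\le x\,(1-c_1Y'/Y).$$
Taking expectations proves (b) with $c=c_14^{-qq'}$. ∎

Start from $Z=\varnothing$ and run three phases, with prices $1/2$, $2/3$ and $5/6$. Each phase has $\lceil c^{-1}\ln(1/\varepsilon)\rceil$ rounds. Let $\Phi_i$ be the value of $\Phi$ after phase $i$. Then $\Phi_0\le2(1+\varepsilon)\mathrm{OPT}'$, and Lemma 5(b) gives $\mathbb E\Phi_i\le A_\lambda+\varepsilon\Phi_0$ for the price $\lambda$ of phase $i$.

For the final set $Z$, put $\Psi=\Phi(Z)+\ell(Z)$. By Lemma 5(a),
$$\Psi\le\Phi_3+\tfrac12(\Phi_0-\Phi_1)+\tfrac23(\Phi_1-\Phi_2)+\tfrac56(\Phi_2-\Phi_3)=\tfrac12\Phi_0+\tfrac16(\Phi_1+\Phi_2+\Phi_3).$$
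Therefore
$$\mathbb E\Psi\le(1+\varepsilon)^2\Bigl(1+\tfrac16\bigl(\tfrac32+\tfrac54+\tfrac{11}{10}+3\varepsilon\bigr)\Bigr)\mathrm{OPT}'\le1.646\,F_1 .$$
By (2), (3) and (5), we always have $\Psi\ge F_1-6\xi n$. By Markov's inequality, the minimum $\Psi_{\min}$ over $O(\log n)$ independent runs satisfies
$$F_1-6\xi n\le\Psi_{\min}\le1.65F_1\tag{6}$$
with probability at least $1-1/n$.

### 2.4 Local simulation

Each point of $V$ lies in $\Gamma^{O(1)}$ gadgets, which can be listed by reading $\Gamma^{O(1)}$ rows. Suppose that, before some round, membership of a gadget in $Z$ can be decided with $Q\ge1$ rows. Then each of the following tasks takes $\Gamma^{O(1)}Q$ rows.

- **List the edges of $H_Z$ at a terminal $x\ne\rho$.** Test the gadgets containing $x$.
- **Find the cell of $x$ at a given level, or learn that it is not small.** Search from $x$, stopping at $\rho$ or after more than $1/\xi$ terminals.
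- **List the at most $2^{qq'}$ bids of a gadget.** Only the cells of its terminals matter. Cells that are not small need not be told apart, since they are all blue. Colors are drawn on first use and stored.
- **List the bids that share a cell with a given bid.** The gadget of each such bid contains a terminal of that small cell, so there are $\Gamma^{O(1)}$ of them.

Step 4 asks for a maximal independent set in the graph that joins bids sharing a cell. Name each bid canonically by its gadget and a set of (level, terminal) pairs, and treat invalid names as isolated vertices. This graph has $n^{O(1)}$ vertices and degree $\Gamma^{O(1)}$. By [G], membership in $Z'$ can be decided with $\Gamma^{O(1)}Q$ rows. The number of rounds is an absolute constant, so membership in the final $Z$ costs $\Gamma^{O(1)}$ rows.

Charge the value of each small cell, and the loss of each gadget of $Z$, to its first terminal in $T$. The charges sum to $\Psi$. Each terminal's charge is at most $\Gamma^{O(1)}$ and can be computed with $\Gamma^{O(1)}$ rows. By Hoeffding's inequality, $\Gamma^{O(1)}$ random terminals give an estimate of $\Psi$ within $\pm\xi n$ with probability at least $1-n^{-2}$.

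Return the least estimate over all runs, plus $7\xi n$. By (6), this proves Proposition 3. ∎

## 3. Large scales

Zelikovsky [Z] and Du [D] showed that edges incident to terminals suffice for factor $5/3$. We show that the rows of a few random points improve this factor slightly.

**Lemma 6.** Fix $N\subseteq V$ and an edge set $E$. Let $S$ contain each point independently with probability $p\in(0,1)$. With probability at least $1-8p$, there is an edge set of weight at most $(5/3-p^2/8)\,w(E)$ that connects every pair of $N$ connected by $E$, and in which every edge has an endpoint in $N\cup S$.

*Proof.* After deletions and shortcuts, we may assume that $E$ is a forest of weight $W>0$ whose vertices outside $N$ have degree at least 3. Call those vertices *inner*. Split the forest at the points of $N$, and root each resulting tree at a leaf.

For an inner vertex $u$, let $k_u\ge2$ be its number of children. Let $t(u)$ be a nearest descendant leaf in the tree, at tree distance $h(u)$. Order the children so that $t(u)$ lies in the subtree of the first. For a leaf $u$, put $t(u)=u$ and $h(u)=0$. For inner $u$, define
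$$m(u)=(k_u-1)h(u),\qquad\sigma(u)=\sum_{c\text{ child of }u}\bigl(w(u,c)+h(c)-h(u)\bigr).$$
Every term of $\sigma(u)$ is nonnegative.

Let $M=\sum_um(u)$ and $\Sigma=W-M$. By telescoping, a tree whose root $x$ has child $y$ contributes $w(x,y)+h(y)+\sum_u\sigma(u)$ to $\Sigma$. Also $h(c)\le h(u)+\sigma(u)$ for each child $c$ of $u$. Hence, for every inner $u$,
$$\sigma(u)\le\Sigma,\qquad h(u)\le\Sigma.\tag{7}$$

Given sets $X\subseteq Y$ of inner vertices, let the *port* of $u$ be $u$ if $u\in X$, and $t(u)$ otherwise. Build a network as follows.

- Join each $u\in Y$ to the ports of its children.
- For inner $u\notin Y$, join the ports of its first two children to each other, and join the ports of its other children to $t(u)$.
- Join each root to the port of its child.

By induction from the leaves, the port of $u$ is connected to all leaves below $u$. So the network connects the required pairs. By the triangle inequality, its weight is at most
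$$W+\sum_{\text{inner }u\notin X}h(u)+\sum_{\text{inner }u\notin Y}(k_u-2)h(u).\tag{8}$$

Color the inner vertices from the top down with three colors, so that each differs from its parent and the first two children of a vertex differ from each other. No network edge has both ends in one color class. Let $I$ be a uniformly random color class, and consider two choices of $X$ and $Y$.

*First choice.* Let $X=Y$ consist of $I$ and the inner vertices in $S$. Every edge has an endpoint in $N\cup S$. Write $m(S)$ for the sum of $m(u)$ over inner $u\in S$. The average of (8) over $I$ is
$$W+\tfrac23(M-m(S))=\tfrac53W-\tfrac23\Sigma-\tfrac23m(S).\tag{9}$$

*Second choice.* Fix an inner vertex $v$. Let $Y=I\cup\{v\}$, and let $X$ be $I$ with $v$ and its children removed. Every edge has an endpoint in $N$. The children of $v$ satisfy $\sum_ch(c)\le m(v)+h(v)+\sigma(v)$. By (7), the average of (8) is at most
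$$W+\tfrac23(M-m(v))+h(v)+\tfrac13\sum_ch(c)\le\tfrac53W+\Sigma-\tfrac13m(v).\tag{10}$$

If some $m(v)\ge p^2W$, average (9) and (10) with weights $3/5$ and $2/5$. Some network then weighs at most $(\frac53-\frac2{15}p^2)W$, which suffices. If $M\le W/2$, then (9) is at most $\frac43W$, which also suffices.

In the remaining case, $m(S)$ has mean $pM\ge pW/2$ and variance at most $p^3WM$. By Chebyshev's inequality, $m(S)\ge pW/4$ with probability at least $1-8p$. Then (9) is at most $(\frac53-\frac p6)W$. ∎

## 4. Proof of Theorem 1

Assume that $|T|\ge2$ and that $n$ exceeds a suitable constant. With $C$ from Proposition 3, set
$$s=n^{1/(6C)},\qquad\xi=s^{-3},\qquad\mu=\tfrac1{2000},\qquad p=s^{-\mu/3},\qquad J=\lfloor\log_2s\rfloor .$$

**Algorithm.**

1. Compute $\Lambda\in[\mathrm{OPT},3\,\mathrm{OPT}]$ by [CS]. Put $a=s\Lambda/n$ and $\tau_j=4a\cdot2^j$.
2. Starting from $N=\varnothing$, repeatedly add a terminal at distance more than $a$ from $N$ and read its row, until no such terminal remains.
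3. Put each point in $S$ independently with probability $p$, and read the rows of $S$.
4. For $0\le j\le J$, compute the estimate $\widehat F_j$ of $F_{\tau_j}$ from Proposition 3.
5. For $0\le j\le J$, call a pair of $N$ *free* if its distance is at most $\tau_j$. Let $L_j$ be the least weight of a set of edges incident to $N\cup S$ that, together with the free pairs, connects $N$. This needs no further queries.
6. Output $\min_j(\widehat F_j+L_j)$.

Assume that steps 1 and 4 succeed.

**Queries.** The points of $N$ are more than $a$ apart and have a tour of length at most $2\,\mathrm{OPT}$. So $|N|\le2n/s$. Step 3 reads $O(pn)$ rows with probability $1-o(1)$, and step 4 reads $\tilde O(\xi n+\sqrt n)$ rows. The total is $O(pn^2)=O(n^{2-\delta})$ queries, with $\delta=\mu/(18C)$. We abort if this budget is exceeded.

**The output is at least $\mathrm{OPT}$.** Take an edge set attaining $F_{\tau_j}$. Joining two of its components by an edge of length at most $\tau_j$ between terminals does not increase the objective. So we may assume that it connects all pairs of terminals at distance at most $\tau_j$. It then connects the free pairs, and it connects each terminal to $N$. Adding the edges that attain $L_j$ gives $\mathrm{OPT}\le F_{\tau_j}+L_j\le\widehat F_j+L_j$.

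**Choosing a scale.** View an optimal Steiner tree as a union of line segments. Let $g(z)$ be the distance along the tree from a point $z$ to the nearest terminal. Let $f(r)$ be the length of $\{g\le r\}$, and let $\nu(r)$ be the number of points with $g=r$. Since $g$ is piecewise linear with slopes $\pm1$, we have $f(r)=\int_0^r\nu$.

Put $f_j=f(\tau_j/8)$ and $\Delta_j=f_{j+1}-f_j$. Some $j\in\{0,\dots,J\}$ satisfies
$$\Delta_j\le\mu f_j+O(s^{-\mu})\,\mathrm{OPT}.\tag{11}$$
Indeed, if $\Delta_j>\mu f_j$ for all these $j$, then $\Delta_0\le f_1\le(1+\mu)^{-J}\mathrm{OPT}=O(s^{-\mu})\,\mathrm{OPT}$.

Fix this $j$, and write $\tau=\tau_j$ and $\Delta=\Delta_j$. By averaging, there is $r\in(\tau/8,\tau/4)$ with $\tau\nu(r)\le8\Delta$.

**The part near the terminals.** Each component of $\{g\le r\}$ contains a point with $g=r$, unless it is the whole tree. Therefore
$$F_\tau\le f(r)+\tau(\nu(r)+1)\le f(r)+8\Delta+\tau.\tag{12}$$

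Call the nearest point of $N$ to a terminal its *net point*. Two terminals in one component of $\{g\le r\}$ are joined by a chain of terminals with steps at most $2r$: follow the tree path between them and record a nearest terminal at each point. Since $2r+2a\le\tau$, their net points are connected by free pairs.

**The part far from the terminals.** Take the set $\{g>r\}$. From each of its boundary points, add a tree path of length $r$ to a terminal, and then the edge from that terminal to its net point. The result consists of whole edges, because from a boundary point inside an edge the added path continues to the end of that edge. Together with the free pairs, these edges connect $N$. Their weight is at most
$$\mathrm{OPT}-f(r)+(r+a)\nu(r)\le\mathrm{OPT}-f(r)+4\Delta .$$

This edge set does not depend on $S$. Put $\beta=5/3-p^2/8$, which is at least $1.66$ for large $n$. By Lemma 6, with probability at least $1-8p$,
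$$L_j\le\beta\,(\mathrm{OPT}-f(r)+4\Delta).\tag{13}$$

**Adding the two parts.** We have $\tau\le\xi n\tau\le4\Lambda/s$ and $f(r)\ge f_j$. Proposition 3, (12) and (13) give
$$\begin{aligned}\widehat F_j+L_j&\le1.65\,(f(r)+8\Delta)+\beta\,(\mathrm{OPT}-f(r)+4\Delta)+O(\mathrm{OPT}/s)\\&\le\beta\,\mathrm{OPT}+20\Delta-f_j/100+O(\mathrm{OPT}/s).\end{aligned}$$
By (11) and $20\mu=1/100$, this is at most
$$\Bigl(\frac53-\frac{s^{-2\mu/3}}8+O(s^{-\mu})\Bigr)\mathrm{OPT}\le\frac53\,\mathrm{OPT}.$$
The total failure probability is at most $0.01+o(1)$. ∎

## 5. Proof of Theorem 2

We hide a set system in the metric. Hiding special terminals among clusters comes from [CKT], and product weights with matching moments come from [MRTV26]. The new ingredient is to use independent expanding blocks of polylogarithmic size, with logarithmically many matching moments.

Notation starts afresh. Fix a small constant $\zeta>0$ depending on $\eta$, and let $n$ be large. Set
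$$d=\lceil\zeta^{-3}\rceil,\quad h=\lceil\log_2n\rceil,\quad s=2dh,\quad\omega=\frac{\zeta}{8s^2},\quad\beta=\lceil\omega^{-d}\rceil,\quad B=\beta^4,\quad t=\beta^5 .$$
Thus $B$ and $t$ are $(\log n)^{O_\eta(1)}$. Let $m$ be the largest multiple of $B$ with $3m^2\le n$.

### 5.1 Two random set systems

The next lemma uses quadratically spaced interpolation nodes, a standard device in polynomial approximation.

**Lemma 7.** There are distributions $\nu_{\rm yes}$ on $[\omega,1]$ and $\nu_{\rm no}$ on $[0,1]$ with equal moments up to order $s$, such that $\nu_{\rm no}(\{0\})\ge1-\zeta$.

*Proof.* Let $L=8/\zeta$. Take the nodes $x_0=0$, $x_1=1$ and $x_{j+1}=Lj^2$ for $1\le j\le s$. Put $c_i=\prod_{l\ne i}(x_i-x_l)^{-1}$. The signs of the $c_i$ alternate, and Lagrange interpolation gives $\sum_ic_ix_i^r=0$ for $0\le r\le s$.

Let $\nu_{\rm no}$ and $\nu_{\rm yes}$ have masses proportional to $|c_i|$ on the nodes of even and odd index, respectively. Their moments agree up to order $s$. For $1\le j\le s$,
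$$\left|\frac{c_{j+1}}{c_0}\right|=\frac1{Lj^2-1}\prod_{\substack{1\le i\le s\\i\ne j}}\frac{i^2}{|i^2-j^2|}=\frac1{Lj^2-1}\cdot\frac{2(s!)^2}{(s-j)!\,(s+j)!}\le\frac4{Lj^2}.$$
These ratios sum to at most $\zeta$. Finally, divide all nodes by $Ls^2=1/\omega$. ∎

Split $m$ *elements* into blocks of size $B$. In each block draw $t$ independent uniform $d$-subsets, called *proposals*. Give each element $u$ an independent weight $W_u$, drawn from $\nu_{\rm yes}$ in the YES world and from $\nu_{\rm no}$ in the NO world. The system has the following sets, counted with repetition.

- Each element $u$ has $m$ *private* sets equal to $\{u\}$.
- Each proposal $H$ has $d$ sets, called its *slots*. Independently given the weights, $H$ is *retained* with probability $\prod_{u\in H}W_u$. If it is retained, one uniformly random slot equals $H$ and the others are empty. Otherwise the slots are the $d$ singletons of $H$ in uniformly random order.

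There are $m^2+d\beta m\le2m^2$ sets. Name the elements and the sets by independent uniform permutations. A *probe* of an element name returns the names of all sets containing that element. A probe of a set name returns the names of its elements.

**Lemma 8.** For any algorithm making at most $Q=\lfloor m/(8(B+dt))\rfloor$ probes, the transcripts in the two worlds have total variation distance $o(1)$.

*Proof.* We may assume that the algorithm is deterministic. For the analysis, we track *exposed* elements and *opened* proposals by these rules.

- Probing an element or one of its private sets exposes that element.
- Probing a slot opens its proposal.
- Opening a proposal exposes its elements.
- After each probe, proposals with at least two exposed elements are opened one at a time, in a fixed order, until none remains unopened.

Abort the run, without answering the current probe, when some block is about to open its $s$-th proposal.

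*The worlds agree until the abort.* Fix the proposals and the names. After each completed probe, record the slot contents of all opened proposals. For every other proposal with an exposed element, record which slot contains that one element. This record determines the answers.

A given record prescribes the contents of fewer than $s$ proposals per block, and the slot of a single element in some other proposals. A prescription of the second kind has probability $1/d$, whatever the weights are. So the probability of the record, given the weights, is a polynomial of degree less than $s$ in each $W_u$. By Lemma 7 its expectation is the same in both worlds. It remains to show that an abort has probability $o(1)$.

*The blocks expand.* Reveal the $ds$ entries of $s$ given proposals of a block one at a time. Each repeats an earlier entry with conditional probability at most $2ds/B$. A union of size at most $(d-\frac32)s$ needs at least $3s/2$ repeats. The probability that this happens for some $s$ proposals in some block is at most
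$$m\,t^s\,2^{ds}(2ds/B)^{3s/2}=m\bigl(2^d(2ds)^{3/2}/\beta\bigr)^s\le m2^{-s}=o(1).$$
Fix an unnamed set system in which it does not happen. Only the names are now random.

*Each block is hit rarely.* A probe *hits* a block if it exposes a new element or opens a new proposal there. Each probe hits at most one block, so at most $QB\le m/8$ elements are ever exposed.

Call a set *identified* if it has been probed or is a slot of an opened proposal. The *trace* of a set is its intersection with the exposed elements. Condition on the objects probed so far, on the names of the exposed elements and identified sets, and on the trace of the set with each name. This information determines all earlier answers.

Under this conditioning, any other element name refers to a uniform unexposed element. Any other set name refers to a uniform unidentified set with the known trace. Probes of exposed elements and of identified sets hit nothing, and every set with at least two exposed elements is identified. For a fixed block, three cases remain.

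- A probe of an unexposed element hits the block with probability at most $2B/m$.
- For an unidentified set with trace $\{u\}$, there are at least $m-Q\ge m/2$ candidates. Only the $dt$ slots of the block can hit it.
- For an unidentified set with empty trace, there are at least $m^2/2$ candidates. At most $Bm+dt$ of them hit the block.

So each probe hits the block with conditional probability at most $2(B+dt)/m$. The probability that some block is hit at least $h$ times is at most
$$m\bigl(2Q(B+dt)/m\bigr)^h\le m4^{-h}=o(1).$$

Finally, suppose a block with fewer than $h$ hits causes an abort. Each hit directly exposes at most $d$ elements. Each proposal opened by the last rule adds at most $d-2$ more. The first $s$ proposals to be opened thus have a union of size at most $dh+(d-2)s=(d-\frac32)s$, which contradicts expansion. ∎

### 5.2 The metric

Create one nonterminal *center* for each set name. The other $k\ge n/3\ge m^2$ points are terminals. Put $p=\zeta/k$ and $A=\lceil\zeta^2m\rceil$.

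Each terminal $x$ independently receives a uniform color in $[A]$ and a set $S_x$ that contains each element independently with probability $p$. Call $x$ *special* if $S_x\ne\varnothing$. The distance between distinct points is:

- $1/n$ between nonspecial terminals of the same color;
- $1$ between a terminal $x$ and a center whose set meets $S_x$;
- $2$ otherwise.

This is a metric, because the pairs at distance $1/n$ form cliques that are at distance 2 from all other points.

**Lemma 9.** With probability $1-O(\sqrt\zeta)$, a YES instance has $\mathrm{OPT}\le(1+O(\sqrt\zeta))\zeta m$, and a NO instance has $\mathrm{OPT}\ge(2-O(\sqrt\zeta))\zeta m$. The implied constants are absolute.

*Proof.* Call $(x,u)$ an *incidence* if $u\in S_x$. With probability $1-o(1)$ there are $(1\pm\zeta)\zeta m$ incidences. The probability that some $|S_x|\ge2$ is at most $k(mp)^2\le\zeta^2$. Outside this event, incidences correspond to special terminals.

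*YES.* Put $\pi=\ln(1/\zeta)/(d\beta)\le\omega^d$. Mark each retained proposal $H$ with probability $\pi/\prod_{u\in H}W_u$. Then the proposals are marked independently with probability $\pi$, regardless of their contents. The expected number of marked proposals is $m\beta\pi\le\zeta^2m$. An element lies in no marked proposal with probability $(1-\pi d/B)^t\le\zeta$.

Connect the nonspecial terminals within each color, at total cost at most 1. Join one nonspecial terminal of each color and the center of each marked proposal by a path, at cost at most 2 per point. Attach each special terminal at cost 1 if its element lies in a marked proposal, and at cost at most 2 otherwise.

Beyond one unit per incidence, this costs at most $1+2A$, plus 2 per marked proposal, plus 1 per incidence whose element lies in no marked proposal. That sum has expectation $O(\zeta^2m)$. Markov's inequality gives the claim.

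*NO.* Call an incidence $(x,u)$ *good* if $W_u=0$ and $u$ lies in no other $S_y$. The expected number of incidences that are not good is at most $2\zeta^2m$. By Markov's inequality, with probability $1-O(\sqrt\zeta)$ there are at least $(1-O(\sqrt\zeta))\zeta m$ good ones.

If $(x,u)$ is good, every set containing $u$ equals $\{u\}$. So $x$ is the only terminal in its component of the graph of distances less than 2. Connecting $g$ such terminals takes at least $g-1$ edges of length 2. ∎

**Lemma 10.** An algorithm making $q$ expected distance queries on this random metric can be simulated exactly with $O_\zeta(q/n)$ expected probes of the set system.

*Proof.* The simulator draws the colors in advance and decides the bits $[u\in S_x]$ only when needed. Whenever it sets a bit to 1, it will have probed $u$. A query between two centers is answered 2.

For a query between a terminal $x$ and a center, toss $d$ coins with heads probability $p$. The $i$-th coin decides the bit of $x$ for the $i$-th element of the center's set, in name order. The coin is ignored if there is no such element or if that bit was already decided.

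Tails require no probe. On heads, probe the set to find the element $u$, and then probe $u$. This reveals whether $u$ lies in a set queried against $x$ earlier, and hence whether the bit was already decided. The simulator now knows every decided 1-bit of $x$ and all sets containing those elements, so it can answer the query.

For a query between two terminals, compare their colors. If the colors differ, answer 2. Otherwise *resolve* each of the two terminals, unless it is already resolved: toss one coin for every element, and probe the element on heads to see whether its bit was already decided. This determines $S_x$, and so it determines the answer. No more coins are tossed for a resolved terminal.

Every bit is decided by a fresh coin, so the simulation is exact. It remains to count the resolved terminals.

In expectation, at most $4q/A$ terminals take part in $A/2$ or more color comparisons. Consider a terminal with fewer than $A/2$ earlier comparisons, all negative. Condition on the set system, all sets $S_x$, the algorithm's random bits, all other colors, and the earlier comparison outcomes. The terminal's color is then uniform on at least $A/2$ values, so its next comparison is positive with probability at most $2/A$. Summing over both ends of all queries, at most $8q/A$ terminals are resolved in expectation.

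The expected number of probes is therefore at most $2p\,(dq+8qm/A)=O_\zeta(q/n)$. ∎

**Proof of Theorem 2.** Suppose an algorithm estimates within factor $2-\eta$ using at most $q$ expected queries on every instance. Guess YES when its output is at most $(2-\eta/2)\zeta m$. By Lemma 9, for small enough $\zeta$, the probabilities of guessing YES in the two worlds differ by at least $1/4$.

Simulate the algorithm by Lemma 10, and stop after $Q$ probes. By Markov's inequality, stopping changes each probability by $O_\zeta(q/(nQ))$. Lemma 8 now gives
$$\tfrac14\le o(1)+O_\zeta\bigl(q/(nQ)\bigr).$$
Hence $q=\Omega_\zeta(nQ)=n^{3/2}/(\log n)^{O_\eta(1)}$. ∎

## References

- [BD] A. Borchers, D.-Z. Du. The $k$-Steiner ratio in graphs. *SIAM J. Comput.*, 1997.
- [CKT] Y. Chen, S. Khanna, Z. Tan. Query complexity of the metric Steiner tree problem. SODA 2023. arXiv:2211.03893.
- [CRT] B. Chazelle, R. Rubinfeld, L. Trevisan. Approximating the minimum spanning tree weight in sublinear time. *SIAM J. Comput.*, 2005.
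- [CS] A. Czumaj, C. Sohler. Estimating the weight of metric minimum spanning trees in sublinear time. *SIAM J. Comput.*, 2009.
- [D] D.-Z. Du. On component-size bounded Steiner trees. *Discrete Appl. Math.*, 1995.
- [G] M. Ghaffari. Local computation of maximal independent set. FOCS 2022. arXiv:2210.01104.
- [KZ] M. Karpinski, A. Zelikovsky. New approximation algorithms for the Steiner tree problems. *J. Comb. Optim.*, 1997.
- [MRTV25] S. Mahabadi, M. Roghani, J. Tarnawski, A. Vakilian. Sublinear metric Steiner tree via improved bounds for set cover. ITCS 2025.
- [MRTV26] S. Mahabadi, M. Roghani, J. Tarnawski, A. Vakilian. Tight bounds for sublinear metric Steiner tree. arXiv:2611.11986.
- [MTV] S. Mahabadi, J. Tarnawski, A. Vakilian. A better lower bound for sublinear metric Steiner tree. arXiv:2610.41666.
- [NO] H. N. Nguyen, K. Onak. Constant-time approximation algorithms via local improvements. FOCS 2008.
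- [RZ] G. Robins, A. Zelikovsky. Tighter bounds for graph Steiner tree approximation. *SIAM J. Discrete Math.*, 2005.
- [TZ] M. Thorup, U. Zwick. Compact routing schemes. SPAA 2001.
- [Z] A. Zelikovsky. An 11/6-approximation algorithm for the network Steiner problem. *Algorithmica*, 1993.
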